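\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\cC}{\mathcal{C}_\varpi}

\begin{document}

\title{Instabilities in the mean field limit\\ near Penrose stable equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Vlasov equation on $\T^d$, $d\ge2$, with the Coulomb potential or a
nondegenerate $\mathcal C^2$ potential. We prove that a homogeneous equilibrium
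is nonlinearly unstable in $L^1$, under perturbations of arbitrarily small
energy, unless all its one-dimensional marginals are unimodal about a common
center. This covers an open and dense set of equilibria, Penrose stable or not.
We also prove that any two homogeneous equilibria with the same momentum and
energy are joined by a solution, up to arbitrarily small errors in Wasserstein
distance. For smooth potentials, the $N$ particle system shows both behaviors
within times of order $\log N$.
\end{abstract}

\section{Introduction}

Let $N$ particles move in $\T^d\times\R^d$, with $\T=\R/\Z$ and $d\ge2$,
according to
\begin{equation}\label{newton}
\dot X_i=V_i,\qquad \dot V_i=-\frac1N\sum_{j\ne i}\nabla\Phi(X_i-X_j).
\end{equation}
The potential $\Phi$ is even and belongs to one of two classes.
\begin{itemize}
\item {\bf A1.} $\Phi\in\mathcal C^2$, and $\widehat\Phi_\ell\neq0$ for all but
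finitely many $\ell\in\Z^d$.
\item {\bf A2.} $\Phi$ is the Coulomb potential with either sign,
$\widehat\Phi_\ell=\pm(2\pi|\ell|)^{-2}$. In this case we only consider the
limit equation \eqref{Vlasov}.
\end{itemize}
The mean field limit of \eqref{newton} is the Vlasov equation
\begin{equation}\label{Vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad
E=-\nabla\Phi\star\rho,\qquad \rho=\int f\,dv .
\end{equation}
In case {\bf A1}, Dobrushin's estimate \cite{Dob} compares the empirical measure
$\mu_N=\frac1N\sum_i\delta_{(X_i,V_i)}$ with any solution $f$:
\begin{equation}\label{dob}
W_1(\mu_N(t),f(t))\le e^{C_\Phi t}\,W_1(\mu_N(0),f(0)).
\end{equation}
Here $W_p$ is the Wasserstein distance of order $p$. In this paper a
\emph{solution} is a continuous probability density satisfying \eqref{Vlasov}
and $f\le C\jb v^{-d-3}$, locally uniformly in time. Its spatial density is
bounded, so it is transported by a well defined flow, and it is determined by
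its value at one time (\cite{Dob} for {\bf A1}, \cite{Loe} for {\bf A2}).

\bigskip

Every probability density $f_\infty(v)$ is stationary, and two kinds of such
equilibria are well understood. If $f_\infty$ violates the linear stability
criterion of Penrose \cite{Pen}, growing modes lead to nonlinear instability
\cite{GS}. Han-Kwan and Nguyen \cite{HN} showed that the particles then leave
$f_\infty$ in times of order $\log N$. If instead $f_\infty$ is a decreasing
function of $|v|$ and the interaction is repulsive, stability follows from the
conservation of energy and Casimirs \cite{Gar,HMRW}. Caglioti and Rousset
\cite{CR1,CR2} proved that the particles then remain close for polynomial times.

The remaining equilibria are Penrose stable, but no conservation law is known
to protect them. Small Gevrey perturbations are Landau damped \cite{MV,GNR}. In
weaker topologies one finds nearby BGK waves \cite{LZ}, nearby linearly unstable
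states \cite{HM}, and long chains of echoes \cite{Bed}. None of these results
produces a departure of fixed size from arbitrarily small perturbations in a
Lebesgue norm. Such subcritical instabilities have long been expected in plasma
physics, because of negative energy modes \cite{MP} and simulations of phase
space holes \cite{BTD}. To our knowledge, none has been proved. We show that
they occur for generic equilibria.

For a unit vector $\omega$, let $F_\omega(w)$ be the density of $w=\omega\cdot
v$ under $f_\infty$.

\begin{definition}\label{centered}
The equilibrium $f_\infty$ is \emph{centered} if there is $v_*\in\R^d$ such that
$$(w-\omega\cdot v_*)\,F_\omega'(w)\le0\qquad\text{for all $\omega$ and $w$.}$$
\end{definition}

Maxwellians are centered. An equilibrium is not centered if one of its marginals
has two humps, or if the position of the maximum of $F_\omega$ is not linear in
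$\omega$. Non-centered equilibria form an open and dense set of probability
densities in the Schwartz class (Section \ref{secproof}). Since Penrose
stability is an open condition, many of them are Penrose stable.

\begin{theorem}\label{thm1}
Consider {\bf A1} or {\bf A2}. Let $f_\infty$ be a probability density in the
Schwartz class which is not centered. There is $\delta_0>0$, depending only on
$f_\infty$, such that for every $\delta>0$ there is a global solution of
\eqref{Vlasov} with
$$
\iint\jb v^2\,|f(0)-f_\infty|\,dx\,dv\le\delta,\qquad
\liminf_{t\to\infty}W_1(f(t),f_\infty)\ge\delta_0 .
$$
Moreover $\|E\|_{L^\infty_{t,x}}\le\delta$, the field vanishes for large $t$,
and $f(t)$ converges weakly to another homogeneous equilibrium.
\end{theorem}

In particular $\|f(t)-f_\infty\|_{L^1}$ reaches a size independent of $\delta$.

The natural topology for empirical measures is the weak one. There, all
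equilibria are unstable, and only momentum and energy restrict the homogeneous
states that can be reached.

\begin{theorem}\label{thm2}
Consider {\bf A1} or {\bf A2}. Let $f^0(dv)$ and $f^1(dv)$ be probability
measures with the same momentum and the same finite kinetic energy. For every
$\delta>0$ there is a global solution of \eqref{Vlasov} with
$$
W_2(f(0),f^0)\le\delta,\qquad \limsup_{t\to\infty}W_2(f(t),f^1)\le\delta .
$$
\end{theorem}

The closest results we know are the following. Reversing time in the damped
solutions of \cite{CM,MV} gives weak departures from a stable equilibrium, but
only of perturbative size. Shnirelman \cite{Shn} studied transitions between
steady Euler flows with equal momentum and energy, using a small external force.
No force is used here.

\begin{corollary}\label{cor}
Consider {\bf A1}. There is $c>0$ such that the following holds whenever
$T_N\to\infty$ and $T_N\le c\log N$.
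\begin{enumerate}
\item For $f_\infty$ as in Theorem \ref{thm1}, there are laws $f^N$ with
$\|\jb v^2(f^N-f_\infty)\|_{L^1}\to0$ such that independent initial data of law
$f^N$ give $\mathbb P\big(W_1(\mu_N(T_N),f_\infty)\ge\delta_0/2\big)\to1$.
\item For $f^0,f^1$ as in Theorem \ref{thm2}, there are initial configurations
with $W_1(\mu_N(0),f^0)\to0$ and $W_1(\mu_N(T_N),f^1)\to0$.
\end{enumerate}
\end{corollary}

Let us describe the mechanism. We add to $f_\infty$ a population of small mass
$\mu$. If its density is modulated in the variable $k\cdot(x+Lv)$, the
modulation stays hidden until times close to $L$. It then emits a short pulse of
field, of size $\eps\ll\mu$, which diffuses the bulk by $\eps^2$, as in
quasilinear theory \cite{DP}. We need $\eps^{-2}$ pulses. Multiplying
modulations with widely separated times, as in a Riesz product, lets the same
small population emit all of them. The modulations also steer this population,
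so that it returns to the bulk the momentum and energy it receives. This balance
is possible when $f_\infty$ is not centered.

The main difficulty is that each pulse leaves large filaments, whose echoes
cannot be estimated over the long wait for the next one. We remove these echoes
exactly. Each pulse is one-dimensional, so at late times it interacts with the
filaments only through one marginal. The previous pulse, in an oblique
direction, makes the filaments' contribution to this marginal so small that it
can be deleted with a negligible effect on the past.

\begin{remark}
The perturbations in Theorem \ref{thm1} are not small in $L^\infty$, and we
obtain no bound on the time of departure in terms of $\delta$. If one only asks
for the departure at some finite time, Lemma \ref{stab} allows smooth, compactly
supported data. We do not treat $d=1$. We also leave open the $L^1$ stability of
centered equilibria which are not decreasing functions of $|v-v_*|$, such as
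anisotropic Gaussians.
\end{remark}

Section \ref{secpulse} introduces the pulses. Sections \ref{secchain} and
\ref{secexact} assemble them into exact solutions, and Section \ref{secproof}
concludes. The estimates on a single pulse are in the appendix.

\paragraph{Notation.}
Let $\varpi=c_d\jb v^{-d-3}$ with $\int\varpi=1$, and let $\|g\|=\sup|g|/\varpi$.
Let $\cC$ be the space of continuous $g$ such that $g/\varpi\to0$ uniformly as
$|v|\to\infty$. A bar denotes the average in the position variable. We fix
$r=d+5$.

A \emph{direction} is a vector $\omega=k/|k|$ with $k\in\Z^d$ primitive. We write
$v=w\omega+v_\perp$. Let $\Pi_\omega$ be the average over the translations
$x\mapsto x+\xi$ with $\xi\perp k$. It keeps the Fourier modes in $\Z k$. We call
$g-\Pi_\omega g$ the \emph{oblique part} of $g$, and define the marginal
$$M_\omega g(x,w)=\int\Pi_\omega g\,dv_\perp .$$
Note that $M_\omega\varpi=c\jb w^{-4}$.

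\section{One-dimensional pulses}\label{secpulse}

Fix a direction $\omega$, an integer $m\ge1$ and a time $L$. Set
$y=2\pi m\,k\cdot x\in\R/2\pi\Z$, and use $2\pi m|k|(t-L)$ as time variable. If
the density depends only on $(t,y)$, the marginal of $f$ solves
\begin{equation}\label{1d}
\partial_tf+w\partial_yf+E\partial_wf=0,\qquad
\widehat E_n=-in\gamma_n\widehat\rho_n,\qquad\gamma_n=\widehat\Phi_{nmk}.
\end{equation}
There are arbitrarily large $m$ such that
\begin{equation}\label{gamma}
\gamma:=\gamma_1\ne0,\qquad|\gamma_n|\le|\gamma|/n^2 .
\end{equation}
In case {\bf A2} every $m$ works. In case {\bf A1}, $m^2|\widehat\Phi_{mk}|$ tends
to zero, and we take $m$ maximizing it over a tail. In both cases $\gamma\to0$ as
$m\to\infty$. This is why no stability assumption will be needed.

An \emph{amplitude} is a function
$$a(w)=Q\Big(\frac{1+iw}{1-iw}\Big)(1-iw)^{-r},$$
where $Q$ is a polynomial with no zero on the unit circle. Thus
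$|a|\asymp\jb w^{-r}$. By the Fej\'er--Riesz theorem, every smooth, nonnegative,
compactly supported function is a $\mathcal C^1$ limit of functions $|a|^2$.

\begin{proposition}\label{pulse}
Let $a$ be an amplitude and $\nu>0$. Let $F(w)$ range over a set of real
functions with uniform bounds $|\widehat F(\eta)|\le C_0e^{-3|\eta|/4}$ and
$|F^{(i)}|\le C_i\jb w^{-4}$ for all $i$. Assume \eqref{gamma}, with $|\gamma|$
small enough, and let $0<\eps\le|\gamma|$. Then \eqref{1d} has a solution on
$\R$ with the following properties.
\begin{enumerate}
\item For $t\ge0$, $E=0$ and $f=F^+(y-tw,w)$, where
$F^+=F+\frac{\eps}{2\pi\gamma}\Re(iae^{-iy})$.
\item For all $K$, $|\partial_y^KE|\le C_K\eps e^{-c|t|}$.
\item The trajectory equal to $y+tw$ for $t\ge0$ is asymptotic to $Y+tW$ as
$t\to-\infty$. The map $S(y,w)=(Y,W)$ satisfies
\begin{equation}\label{kick}
\big|\partial^\alpha\big(W-w-\eps\,\Re(ae^{-iy})\big)\big|\le\nu\eps\jb w^{-r},
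\qquad|\alpha|\le2 .
\end{equation}
\end{enumerate}
\end{proposition}

We call this solution a \emph{pulse}. From now on $\nu$ is small compared with
$\inf|a|\jb w^r$, and constants may depend on $a$ and $\gamma$, but not on
$\eps$. By \eqref{kick}, $\partial_yW$ has exactly two zeros for each $w$, and
\begin{equation}\label{twist}
\sigma(w):=\ov{(\partial_yW)^2}\asymp\eps^2\jb w^{-2r}.
\end{equation}

The map $S$ is area preserving and $O(\eps)$ close to the identity in
$\mathcal C^2$. It maps the circle at height $w$ to the graph of a function
$w+q(\cdot,w)$, with $|q|\le C\eps\jb w^{-r}$. The flow is Hamiltonian, so
$\ov q=0$. Integrating a function $g(y,w)$ between two such graphs gives
\begin{equation}\label{flux}
\ov{g\circ S}-\ov g=\partial_w\,\ov{\int_w^{w+q}g(\cdot,w')\,dw'} .
\end{equation}
We let $S$ act on functions of $(y,v)$, with $v_\perp$ as a parameter. For
$g=g(v)$ we set $Pg=\ov{g\circ S}$. If $g$ and its first three derivatives are
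$O(\varpi)$, Taylor's formula in \eqref{flux} gives
\begin{equation}\label{ql}
Pg=g+\partial_w\big(\tfrac12\ov{q^2}\,\partial_wg\big)+O(\eps^3\varpi).
\end{equation}
Here $\frac12\ov{q^2}=\eps^2\big(\frac14|a|^2+O(\nu+\eps)\big)$ in $\mathcal C^1$.

The incoming profile of the pulse is $F^-=F^+\circ S^{-1}$. We have
$|F^--F|\le C\eps\jb w^{-r}$. Set $e=\ov{F^-}-F$. Conservation of mass, momentum
and energy shows that $\int w^ie\,dw=0$ for $i=0,1,2$. Apply \eqref{flux} to
$F^-$ and use $\ov q=0$. This gives $e=e_2''$, with
\begin{equation}\label{err}
|e|\le C\eps\jb w^{-r},\qquad
|e_2'|+\jb w^{-1}|e_2|\le C\eps^2\jb w^{-2r},\qquad\int e_2\,dw=0 .
\end{equation}

We now return to $\T^d$ and to the original time. The trajectory of the pulse
equal to $x+tv$ for $t\ge L$ is asymptotic to $x^-+tv^-$ as $t\to-\infty$. Write
$\Sigma_L(x,v)=(x^-,v^-)$ and $y_L=2\pi m\,k\cdot(x+Lv)$. With
$(Y,W)=S(y_L,w)$, we have $y_L\circ\Sigma_L=Y$ and
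\begin{equation}\label{Sigma}
v^-=v+(W-w)\,\omega,\qquad x^-=x+Lv+\frac{Y-y_L}{2\pi m|k|}\,\omega-Lv^- .
\end{equation}
The map $\Sigma_L$ commutes with translations of $x$ and of $v$ orthogonal to
$k$.

\begin{lemma}\label{RL}
Let $\omega'$ be a direction neither parallel nor orthogonal to $\omega$. Let
$Z(x,y,v)\in\cC$ have zero mean in $x$ for each $(y,v)$, and set
$z_L=Z(x,y_L,v)\circ\Sigma_L$. Then, as $L\to\infty$,
$$
\|\ov{z_L}\|\to0,\qquad\sup_{x,w'}\,\jb{w'}^4\,|M_{\omega'}(\psi z_L)|\to0,
$$
uniformly for $\psi(v)$ in a compact set of bounded continuous functions.
\end{lemma}

\begin{proof}
Both quantities are at most $C\|Z\|$. By density we may take $\psi$ smooth and
$Z=e^{2\pi i\ell\cdot x}Z_1(y,v)$, with $\ell\ne0$ and $Z_1$ smooth and compactly
supported. Use $x+Lv$ as position variable, which does not change the two
suprema. By \eqref{Sigma}, $z_L$ is then the product of a fixed smooth, compactly
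supported function and
$$\exp\big(-2\pi iL\,\ell\cdot(v+(W(y,w)-w)\,\omega)\big).$$

Suppose $\ell\cdot\omega\ne0$. Since $\omega'$ is not parallel to $\omega$, both
averages contain an integration in $x$ along which $y$ sweeps the circle. We
remove small neighborhoods of the two zeros of $\partial_yW$ and integrate by
parts.

Suppose $\ell\cdot\omega=0$. Then $\ell\notin\Z k$, so $\ov{z_L}=0$. Also $\ell$
is not parallel to $\omega'$, because $\omega\cdot\omega'\ne0$. The phase
$\ell\cdot v$ is therefore not constant on the hyperplanes
$\omega'\cdot v=w'$, and we integrate by parts there.
\end{proof}

\section{A chain of homogeneous states}\label{secchain}

Let $\omega^1,\dots,\omega^J$ be directions which span $\R^d$, no two of them
parallel or orthogonal. We consider two paths $B(\tau)$ and $H(\tau)$ of
functions of $v$, $\tau\in[0,1]$. They represent the bulk and the total
distribution. We assume the following.
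\begin{itemize}
\item $B$ is bounded in the Schwartz class, $B(0)\ge0$, and
\begin{equation}\label{diff}
\partial_\tau B=\sum_{i=1}^J\omega^i\cdot\nabla\big(D_i(\tau,\omega^i\cdot v)\,
\omega^i\cdot\nabla B\big),
\end{equation}
where each $D_i(\tau,\cdot)$ is smooth, nonnegative and compactly supported.
\item $H(\tau)=\mu\varpi+(\text{polynomial})\,e^{-|v|^2/2}$ is continuous in
$\tau$, has mass one, and has constant momentum and energy. Moreover
$H-B\ge c_0\varpi$ for some $c_0>0$.
\item $[0,1]$ is divided into finitely many equal intervals, on each of which
the $D_i$ are independent of $\tau$ and $H$ is affine.
\end{itemize}

Both theorems will follow from the next statement.

\begin{proposition}\label{main}
For every $\delta>0$ there is a global solution of \eqref{Vlasov} such that
$$f(0)\ge B(0),\qquad W_2(f(0),H(0))\le\delta,\qquad
\|E\|_{L^\infty_{t,x}}\le\delta .$$
Its field vanishes for large $t$, and $f(t)\to H(1)$ in $W_2$ as $t\to\infty$.
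\end{proposition}

In this section we construct its homogeneous part. To leading order, a pulse
cannot change the marginal in its own direction. The following lemma shows that,
with several directions, this constraint reduces to the conservation laws.

\begin{lemma}\label{alg}
Let $Z$ be a polynomial times $e^{-|v|^2/2}$, with zero mass, momentum and
energy. Then $Z=\sum_i\omega^i\cdot\nabla\Gamma^i$, where the $\Gamma^i$ have the
same form and $M_{\omega^i}\Gamma^i=0$.
\end{lemma}

\begin{proof}
Write $Z=p(\nabla)e^{-|v|^2/2}$. The polynomial $p$ has no constant or linear
term, and its quadratic part is traceless. It suffices to show that $p$ lies in
the ideal generated by the products $(\omega^i\cdot\eta)(n\cdot\eta)$ with
$n\perp\omega^i$.

A symmetric matrix orthogonal to all these quadratic forms has every $\omega^i$
as an eigenvector. These vectors span $\R^d$ and no two are orthogonal, so the
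matrix is scalar. Hence the ideal contains all traceless quadratic forms. It
then contains all cubic monomials, since
$\eta_1^3=\eta_1(\eta_1^2-\eta_2^2)+\eta_2(\eta_1\eta_2)$.
\end{proof}

Let $\eps^{-2}$ be a large multiple of the number of intervals above. We make
$n=J\eps^{-2}$ steps $j=0,\dots,n-1$, grouped in cycles of $J$ steps. The
direction $\omega_j$ runs periodically through $\omega^1,\dots,\omega^J$, and
each cycle advances $\tau$ by $\eps^2$.

Decompose $\partial_\tau H$ by Lemma \ref{alg} on each interval. Set $K_0=H(0)$
and $K_{j+1}=K_j+\eps^2\omega_j\cdot\nabla\Gamma_j$, where $\Gamma_j$ is the term
for the current interval and direction. Then $K_n=H(1)$, and $K_j$ is within
$O(\eps^2)$ of $H(\tau)$ in norm. Also
$$F_j:=M_{\omega_j}K_j=M_{\omega_j}K_{j+1}.$$
The $F_j$ stay in a bounded subset of a fixed finite-dimensional space, and
satisfy the bounds in Proposition \ref{pulse}.

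We choose the parameters in the following order. For each interval and each $i$,
choose an amplitude with $\frac14|a|^2$ close to $D_i$ in $\mathcal C^1$. Then
choose $\nu$ small, then an integer $m$ for each direction so that Proposition
\ref{pulse} applies, and finally $\eps$ small. Step $j$ uses the pulse with
background $F_j$. We attach the index $j$ to the associated objects $S$, $P$,
$F^-$ and $e$.

\begin{lemma}\label{chain}
Let $B_0=B(0)$ and $B_{j+1}=P_jB_j$. There are functions $H_j(v)\in\mu\varpi+\cC$
and $u_j(y,v)\in\cC$ such that
$$
\|H_0-H(0)\|\le C\eps,\qquad H_n=H(1),\qquad H_j-B_j\ge\tfrac12c_0\varpi,
\qquad\|u_j\|\le C\eps,
$$
\begin{equation}\label{uj}
\ov{u_j}=0,\qquad\int(H_j+u_j)\,dv_\perp=F_j^-,\qquad
\ov{(H_j+u_j)\circ S_j}=H_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The bulk.} The operators $P_j$ are positive. By \eqref{ql},
$P_j\varpi\le(1+C_D\eps^2)\varpi$ for small $\eps$, where $C_D$ depends only on
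the $D_i$. Again by \eqref{ql}, one cycle maps $B(\tau)$ to $B(\tau+\eps^2)$, up
to an error of norm $\nu'\eps^2$. The number $\nu'$ is as small as we wish with
the above order of choices. Summing the errors gives
$\|B_j-B(\tau)\|\le c_0/4$.

\emph{The total distribution.} Step $j$ requires the incoming marginal
$F_j+e_j$. Let $e_{j,2}$ be the function in \eqref{err}, and set
$$
\Psi_j=e_{j,2}(\omega_j\cdot v)\,\chi_j(\omega_{j-1}\cdot v,\,v''),\qquad
\lambda_j=(\omega_j\cdot\nabla)(\omega_{j-1}\cdot\nabla)\Psi_j .
$$
Here $v''$ is the component of $v$ orthogonal to both directions. The function
$\chi_j$ is smooth and compactly supported, normalized so that
$M_{\omega_j}\Psi_j=e_{j,2}/(\omega_j\cdot\omega_{j-1})$. Then
$M_{\omega_j}\lambda_j=e_j$. Since $\int e_{j,2}=0$, we also have
$M_{\omega_{j-1}}\lambda_j=0$. On the support of $\Psi_j$ we have
$\jb v\asymp\jb{\omega_j\cdot v}$. Hence \eqref{err} gives
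$$|\lambda_j|\le C\eps\,\varpi/\jb v,\qquad
|\nabla\Psi_j|\le C\eps^2\jb v^{-r}\varpi/\jb v .$$
Put $\Psi_n=\lambda_n=0$ and $H_j=K_j+\lambda_j$. The first three claims follow.

\emph{The modulation.} Drop the index $j$ from the objects of the pulse. Fix
$\chi(v_\perp)$ smooth and compactly supported, with integral one, and set
$$
u'=(F^--\ov{F^-})\,\chi,\qquad\Delta=H_{j+1}-\ov{(H_j+u')\circ S}.
$$
Then $\int(H_j+u')\,dv_\perp=F^-$, so $\int\Delta\,dv_\perp=F_j-\ov{F^+}=0$.

The difference $H_{j+1}-H_j$ is the $w$-derivative of a combination of
$\eps^2\Gamma_j$, $\nabla\Psi_j$ and $\nabla\Psi_{j+1}$. We apply \eqref{flux} to
$H_j+u'$. Since $\ov q=0$, we may subtract $K_j(w,v_\perp)$ inside the integral,
and use $|\nabla K_j|\le C\varpi/\jb v$. We obtain $\Delta=\partial_wG$, with
$$
|G|\le C\eps^2\jb w^{-r}\varpi/\jb v,\qquad
|\partial_wG|\le C\eps\,\varpi/\jb v,\qquad\int G\,dv_\perp=0 .
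$$
With $\sigma$ as in \eqref{twist}, define
$$A=\frac{G\,\partial_yW}{\sigma},\qquad
\theta=\partial_wA\,\partial_yW-\partial_yA\,\partial_wW .$$
Since $S$ preserves area, $\theta\circ S^{-1}=-\partial_Y(A\circ S^{-1})$ has
zero mean. On the other hand,
$$\ov\theta=\partial_w\ov{A\,\partial_yW}=\Delta,\qquad
\int\theta\,dv_\perp=0 .$$
By \eqref{kick} and \eqref{twist},
$$|\theta|\le C\big(\eps^{-1}\jb w^r|G|+|\partial_wG|\big)
\le C\eps\,\varpi/\jb v .$$
Thus $u_j=u'+\theta\circ S^{-1}$ has the required properties.
\end{proof}

\section{Exact Vlasov solutions}\label{secexact}

We shall modify solutions at a positive time and solve backward. The following
continuity property is standard.

\begin{lemma}\label{stab}
Let $f$ be a solution on $[0,s]$ and let $t_0\in[0,s]$. Let $g_i\le C\varpi$ be
continuous probability densities converging weakly to $f(t_0)$. For large $i$,
the solution $f_i$ with $f_i(t_0)=g_i$ exists on $[0,s]$. The fields and the
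characteristics converge uniformly, and $f_i(t)\to f(t)$ in $W_2$.
\end{lemma}

\begin{proof}
As long as $\|E_i\|_\infty\le1+\|E\|_{L^\infty_{t,x}}$, velocities change by a
bounded amount. Hence $f_i\le C'\varpi$ and the solution can be continued. On
such time intervals the densities and currents are bounded, so the $E_i$ are
precompact for uniform convergence. Every limit of $f_i$ solves \eqref{Vlasov}
with bounded density and the value $f(t_0)$ at $t_0$, so it equals $f$. Thus
$E_i\to E$ uniformly, and the bound on $E_i$ is never attained for large $i$.
The characteristics converge because $E$ is log-Lipschitz.
\end{proof}

Fix $\eps$ so small that $h_j:=u_j/(H_j-B_j)$ satisfies $|h_j|\le1/4$, and put
$h_n=0$. Given a solution $f$, let $b$ be the function transported by its flow
with $b(0)=B(0)$, and let $c=f-b$. If $E=0$ for $t\ge s$, we write
$f(t,x,v)=f^\sharp(x-tv,v)$ for $t\ge s$. We define $b^\sharp\in\cC$ and
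$c^\sharp$ in the same way.

\begin{lemma}\label{induction}
For $0\le j\le n$ there is $C_j$ such that, for every $\delta>0$, there is a
global solution whose field vanishes after some time $s$, and which satisfies:
\begin{enumerate}
\item[(a)] $f^\sharp-H_j\in\cC$, $\ \ov{f^\sharp}=H_j$, and
$M_{\omega_j}(f^\sharp-H_j)=0$;
\item[(b)] $C_j^{-1}\varpi\le c^\sharp\le C_j\varpi$;
\item[(c)] $\|\ov{b^\sharp}-B_j\|\le\delta$, and
$\big|M_{\omega_j}[(c^\sharp-\ov{c^\sharp})\,h_j(y,\cdot)]\big|\le\delta\jb w^{-4}$
for every $y$;
\item[(d)] $W_2(f(0),H_0)\le\delta$ and $\|E\|_{L^\infty_{t,x}}\le C\eps+\delta$,
where $C\eps$ bounds the fields of all the pulses.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$ take $f=H_0$. Suppose the statement holds for $j$, and take a solution
with a very small value $\delta'$ in place of $\delta$. Write $\omega=\omega_j$,
$\omega'=\omega_{j+1}$ and $u=u_j$.

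We use two tools. First, let $\kappa(v_\perp)$ be a real Schwartz function whose
Fourier transform equals $1$ on the unit ball and is supported in the ball of
radius $2$. Let $\Lambda_R$ leave $\Pi_\omega g$ unchanged and convolve the
oblique part of $g$ with $R^{d-1}\kappa(Rv_\perp)$. These Fourier multipliers are
uniformly bounded on $\cC$ for $R\ge1$, and converge strongly to the identity.

Second, let $\chi_\omega=\jb w^{1-d}\chi(v_\perp/\jb w)$. For a marginal $g$ we
have $M_\omega(\chi_\omega g)=g$ and $\|\chi_\omega g\|\le C\sup\jb w^4|g|$. We
define $\chi_{\omega'}$ in the same way.

\medskip
\emph{Step 1: frequency cutoff.} The field vanishes for $t\ge s$ if and only if
$\widehat{f^\sharp}(\ell,2\pi\ell t)=0$ for $t\ge s$ and all $\ell\ne0$ with
$\widehat\Phi_\ell\ne0$. This property is preserved by $\Lambda_R$, and so is (a).
Replace $f^\sharp$ by $\Lambda_Rf^\sharp$, and solve backward from time $s$. By
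Lemma \ref{stab}, for large $R$, properties (b)--(d) persist with $2C_j$ and
$2\delta'$. We may therefore assume that the oblique part of $f^\sharp$ has
$v_\perp$-frequencies at most $2R$.

\medskip
\emph{Step 2: the incoming profile.} Let $h=u/\ov{c^\sharp}$. Since
$\ov{c^\sharp}=H_j-\ov{b^\sharp}$, we have $|h-h_j|\le C\delta'$ and $|h|\le1/2$.
Treating $y$ as a parameter, define
$$
Z'=(c^\sharp-\ov{c^\sharp})\,h,\qquad
Z=f^\sharp-H_j+\Lambda_{R'}Z'-\chi_\omega M_\omega Z',
$$
where $R'\ge R$ is large. For each $y$, the function $Z\in\cC$ has zero mean in
$x$, and $M_\omega Z=0$ by (a). Its oblique part has $v_\perp$-frequencies at
most $2R'$. Set
$$g_L=H_j+u(y_L,v)+Z(x,y_L,v).$$
The variable $y_L$ depends only on $k\cdot x$ and $w$. Hence, by \eqref{uj},
\begin{equation}\label{exactmarg}
M_\omega g_L=F_j^-(y_L,w).
\end{equation}
By (b) and (c), for $\delta'$ small and $R'$ large, and for all $L$,
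\begin{equation}\label{riesz}
\big\|g_L-b^\sharp-c^\sharp\,(1+h(y_L,v))\big\|\le(100\,C_j)^{-1}.
\end{equation}
Finally, $h$ has zero mean in $y$, so $g_L\rightharpoonup f^\sharp$ as
$L\to\infty$. We now fix $s'=s+4R'|k|$. From here on only $L$ varies, and $o(1)$
refers to the norm $\|\cdot\|$ as $L\to\infty$.

\medskip
\emph{Step 3: the outgoing profile.} Let $z_L=Z(x,y_L,v)\circ\Sigma_L$. By the
commutation property of $\Sigma_L$, we have $M_\omega z_L=0$, and the oblique
part of $z_L$ still has $v_\perp$-frequencies at most $2R'$. Define
$$
\zeta_L=\ov{z_L}+\Lambda_{2R'}\big[\chi_{\omega'}M_{\omega'}(z_L-\ov{z_L})\big].
$$
Lemma \ref{RL} gives $\zeta_L=o(1)$. The function in brackets only has nonzero
Fourier modes parallel to $\omega'$, and these are oblique. Therefore
$$\ov{\zeta_L}=\ov{z_L},\qquad M_\omega\zeta_L=0 .$$
We also have $M_{\omega'}\zeta_L=M_{\omega'}z_L$. Indeed, taking the marginal
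restricts the Fourier transform in $v$ to the line $\R\omega'$, and the
multiplier of $\Lambda_{2R'}$ equals $1$ on the spectrum of $z_L$. We set
\begin{equation}\label{newprofile}
f^\sharp_{\rm new}=g_L\circ\Sigma_L-\zeta_L
=\big((H_j+u)\circ S_j\big)(y_L,v)+z_L-\zeta_L .
\end{equation}
The first term on the right has mean $H_{j+1}$, by \eqref{uj}, and only has
Fourier modes in $\Z k$. So $f^\sharp_{\rm new}$ satisfies (a) at rank $j+1$.

\medskip
\emph{Step 4: the new solution.} For $t\ge s'$, let $f_{\rm new}$ be transported
by the field of the pulse placed at time $L$, and equal to
$f^\sharp_{\rm new}(x-tv,v)$ for $t\ge L$. We claim that it solves
\eqref{Vlasov} exactly on $[s',\infty)$.

By \eqref{exactmarg} and $M_\omega\zeta_L=0$, the marginal $M_\omega f_{\rm new}$
is the pulse itself, so it produces the right field. It remains to see that the
oblique part has zero density. Decompose it under the translations of $x$
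orthogonal to $k$. The characters are given by the projections $\ell_\perp$ of
the vectors $\ell\in\Z^d\setminus\Z k$, and $|\ell_\perp|\ge1/|k|$. The pulse
does not affect the transverse motion. So at time $t$ each component is
$e^{-2\pi it\ell_\perp\cdot v_\perp}$ times a function with
$v_\perp$-frequencies at most $4R'$. Its integral in $v_\perp$ vanishes for
$t\ge s'$, which proves the claim.

Before time $s'$ the field of the pulse is exponentially small in $L$, while
$\nabla y_L=O(L)$. Hence
$$f_{\rm new}(s',x,v)=g_L(x-s'v,v)+o(1).$$
This function is positive and $O(\varpi)$ by \eqref{riesz}. It has mass one by
(a), and converges weakly to $f(s')$. Lemma \ref{stab} extends $f_{\rm new}$ to
$[0,s']$ for large $L$, and gives (d).

It also gives $b_{\rm new}(s')=b(s')+o(1)$, and therefore
$b^\sharp_{\rm new}=b^\sharp\circ\Sigma_L+o(1)$. Then (b) follows from
\eqref{riesz}, with $C_{j+1}=16\,C_j$. Lemma \ref{RL}, applied to
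$b^\sharp-\ov{b^\sharp}$, gives
$\ov{b^\sharp_{\rm new}}=P_j\ov{b^\sharp}+o(1)$. This is the first part of (c).

For the second part, use \eqref{newprofile}. Up to $o(1)$,
$c^\sharp_{\rm new}$ is the sum of a function with Fourier modes in $\Z k$ and a
function of the form treated in Lemma \ref{RL}. The first contributes nothing,
because $\Pi_{\omega'}$ keeps only its mean. For the second we apply the lemma
with $\psi=h_{j+1}(y,\cdot)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Apply Lemma \ref{induction} with $j=n$, and with $\eps$ and $\delta$ small. The
function $c$ is transported and is positive at late times, so $f(0)\ge B(0)$. At
late times $f(t)=f^\sharp(x-tv,v)$. This converges weakly to
$\ov{f^\sharp}=H(1)$, with constant second moment, hence in $W_2$.
\end{proof}

\section{Instability in $L^1$ and in Wasserstein distance}\label{secproof}

We shall use the following fact. Hermite expansions converge in the Schwartz
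class, so a Schwartz function can be approximated in the norm $\|\cdot\|$ by
polynomials times $e^{-|v|^2/2}$. Small errors in mass, momentum and energy can
be corrected by adding a small combination of $(1,v,|v|^2)e^{-|v|^2/2}$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Approximate $f^0$ and $f^1$ in $W_2$ by smooth, compactly supported densities
$g^0$ and $g^1$. After a small translation and dilation, these have equal
momentum and energy. For small $\mu$, choose $H(0)$ and $H(1)$ of the required
form, within $\mu/2$ in norm of $(1-\mu)g^0+\mu\varpi$ and
$(1-\mu)g^1+\mu\varpi$, with the same mass, momentum and energy as these
functions. Apply Proposition \ref{main} to the affine path, with $B=0$ and
$D_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first claim that $0$ is interior to the convex hull of the vectors
$$F_\omega'(w)\,(\omega,w)\in\R^{d+1},\qquad|\omega|=1,\ w\in\R .$$
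Otherwise there is $(\beta,\beta_0)\ne0$ with
$(\beta\cdot\omega+\beta_0w)F_\omega'(w)\le0$ for all $\omega$ and $w$.
Integrating in $w$ gives $\beta_0\ge0$. If $\beta_0=0$, some $F_\omega$ is
monotone, which is impossible. So $\beta_0>0$, and $f_\infty$ is centered at
$-\beta/\beta_0$, a contradiction.

Choose finitely many nonzero vectors of this family, with parameters
$(\omega^i,w_i)$, whose convex hull contains $0$ in its interior. After a small
perturbation, the $\omega^i$ are directions as in Section \ref{secchain}. Let
$\phi_i$ be a smooth bump near $w_i$ with $\int\phi_i^2=1$, and define
$$
\mathcal L_i=\omega^i\cdot\nabla\big(\phi_i^2(\omega^i\cdot v)\,
\omega^i\cdot\nabla\,\big),\qquad
\xi_i(B)=\int\phi_i^2\,(M_{\omega^i}B)'\,(\omega^i,w)\,dw .
$$
The flow of $\mathcal L_i$ conserves mass, and changes momentum and energy at the
rate $-\xi_i(B)$. For narrow bumps, the first $d$ components of each
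$\xi_i(f_\infty)$ are not all zero, and $0$ is interior to the convex hull of
these vectors.

Consider $\partial_\tau B=\sum_i\alpha_i(\tau)\mathcal L_iB$ with
$B(0)=f_\infty$, where $\alpha_i\ge0$ and $\sum_i\alpha_i=1$. This is a diffusion
generated by smooth vector fields with bounded derivatives. Thus $B$ is
nonnegative and bounded in the Schwartz class for $\tau\le1$, uniformly in
$\alpha$. Hence the two properties of the $\xi_i(B(\tau))$ persist uniformly for
$\tau\le\tau_0$, where $\tau_0>0$ does not depend on $\alpha$. In particular
$|\int\phi_i^2\,\omega^i\cdot\nabla B\,dv|\ge c$. By the Schwartz bounds and the
Cauchy--Schwarz inequality,
$$
\frac d{d\tau}\|B\|_{L^2}^2=-2\sum_i\alpha_i\int\phi_i^2\,
|\omega^i\cdot\nabla B|^2\,dv\le-c' .
$$
By compactness, $W_1(B(\tau_0),f_\infty)\ge2\delta_0$, for some $\delta_0>0$
independent of $\alpha$.

Divide $[0,\tau_0]$ into $p$ equal intervals. On each of them take $\alpha$
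constant, with $\sum_i\alpha_i\xi_i(B)=0$ at the left endpoint. The momentum and
energy of $B$ then vary by $O(1/p)$ on $[0,\tau_0]$. Rescale $\tau$ to $[0,1]$.
Given $\mu>0$, for $p$ large there is a piecewise affine path $H$ as in Section
\ref{secchain} with
$$\|H(\tau)-(1-\mu)B(\tau)-\mu\varpi\|\le\mu/2 .$$
Apply Proposition \ref{main} to $H$ and $(1-\mu)B$, with a tolerance less than
$\mu$. For small $\mu$, the limit $H(1)$ is at $W_1$ distance at least $\delta_0$
from $f_\infty$. Since $f(0)\ge(1-\mu)f_\infty$,
$$
\iint\jb v^2|f(0)-f_\infty|\le\iint\jb v^2f(0)-(1-2\mu)\int\jb v^2f_\infty
\le C\mu .
$$
The last inequality holds because $f(0)$ is $W_2$ close to $H(0)$. It remains to
take $\mu$ small.
\end{proof}

The convex hull condition in this proof is equivalent to $f_\infty$ not being
centered, and it is an open condition. It is also dense: approximate $f_\infty$
by a compactly supported density and add a small, distant bump.

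\begin{proof}[Proof of Corollary \ref{cor}]
Let $f^\delta$ be the solutions in Theorem \ref{thm1} or \ref{thm2}. Choose
$\delta_N\to0$ so slowly that $f^{\delta_N}(T_N)$ is within $\delta_N$ of its
limit in $W_2$. Sample the particles independently from $f^N=f^{\delta_N}(0)$.
These laws have bounded second moments, so \cite[Theorem 1]{FG} gives
$\mathbb E\,W_1(\mu_N(0),f^N)\le CN^{-1/(2d)}$. By \eqref{dob},
$$\mathbb E\,W_1(\mu_N(T_N),f^{\delta_N}(T_N))\to0$$
if $cC_\Phi<1/(2d)$. Both statements follow.
\end{proof}

\appendix

\section{Estimates on the pulses}

We prove Proposition \ref{pulse}. Equation \eqref{1d} is invariant under
$(t,y)\mapsto(-t,-y)$, so we prove the reflected statement. The initial datum is
$$F+\beta\,\Re(iae^{iy}),\qquad\beta=\frac{\eps}{2\pi\gamma},\qquad|\beta|\le1 .$$
Constants are now independent of both $\eps$ and $\gamma$.

The function $\widehat a(t)=\int ae^{-iwt}dw$ vanishes for $t\le0$. For $t>0$ it
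is $t^{r-1}e^{-t}$ times a polynomial. So the solution is free, with $E=0$, for
$t\le0$. Let $\rho^0$ be the density of the free evolution. Its field is
$$E^0=\frac\eps{2\pi}\Re(\widehat a(t)e^{iy}),\qquad\text{and}\qquad
\int E^0(t,y+wt)\,dt=\eps\,\Re(ae^{iy}).$$
We write $\rho=\rho^0+\rho^1$ and $E=E^0+E^1$.

\medskip
\noindent\emph{Step 1: damping.} We follow the method of \cite{GNR}, which
simplifies at weak coupling. The profile $g(t,y,w)=f(t,y+tw,w)$ satisfies
\begin{align}
\partial_t\widehat g(t,n,\eta)&=-(\eta-nt)\sum_{\ell\neq0}\ell\gamma_\ell\,
\widehat\rho_\ell(t)\,\widehat g(t,n-\ell,\eta-\ell t),\label{a1}\\
\widehat{\rho^1}_n(t)&=-\sum_{\ell\neq0}\int_0^tn(t-s)\,\ell\gamma_\ell\,
\widehat\rho_\ell(s)\,\widehat g(s,n-\ell,nt-\ell s)\,ds .\label{a2}
\end{align}
Set $|n,\eta|=|n|+|\eta|$, and
$$\lambda(t)=\tfrac14\big(1+(1+t)^{-1/2}\big),\qquad
A_t(n,\eta)=e^{\lambda(t)|n,\eta|}(1+|n,\eta|)^3 .$$
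The weight $A_t$ is submultiplicative. Consider the bound
\begin{equation}\label{a3}
A_t(n,nt)\,|\widehat\rho_n(t)|\le2C_*|\beta|\,|n|^{-1/2}(1+t)^{-3},\qquad n\ne0,
\end{equation}
where $C_*$ is such that $\rho^0$ satisfies it with $C_*$ in place of $2C_*$.
Under \eqref{a3}, equation \eqref{a1} gives
$$A_t|\partial_t\widehat g|\le C|\gamma|(1+t)^{-2}|n,\eta|\,
\sup_{n,\eta}A_t|\widehat g| .$$
Since $\partial_tA_t=-\frac18(1+t)^{-3/2}|n,\eta|A_t$, the quantity
$\sup A_t|\widehat g|$ does not increase when $|\gamma|$ is small.

We insert this in \eqref{a2}. Put $x_1=|\ell,\ell s|$ and
$x_2=|n-\ell,nt-\ell s|$. Using
$\lambda(s)-\lambda(t)\ge\frac18(t-s)(1+t)^{-3/2}$, we bound
$A_t(n,nt)|\widehat{\rho^1}_n(t)|$ by
$$
C|\gamma\beta|\sum_{\ell\ne0}|\ell|^{-3/2}\int_0^t
\frac{|n|(t-s)}{(1+s)^3}\,e^{-\frac{|n|(t-s)}{8\sqrt{1+t}}}
\Big(\frac1{(1+x_1)^3}+\frac1{(1+x_2)^3}\Big)ds .
$$
We claim that each integral is at most $C|n|^{-1}(1+t)^{-3}$. This is clear for
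$t\le1$. For $t\ge1$ and $s\le t/2$, the exponential absorbs all powers of $n$
and $t$. For $s\ge t/2$ we use
$$\int_0^t|n|(t-s)\,e^{-\frac{|n|(t-s)}{8\sqrt{1+t}}}ds\le\frac{C(1+t)}{|n|}$$
and distinguish the following cases.
\begin{itemize}
\item The term with $x_1$ is fine because $x_1\ge t/2$. The same applies to the
term with $x_2$ where $x_2\ge s/2$.
\item If $\ell=n$, then $x_2=|n|(t-s)$, and we integrate directly.
\item If $\ell\ne n$ and $x_2<s/2$, then $|n|(t-s)\ge s/2$. Half of the
exponential then gives a factor $e^{-c\sqrt t}$.
\end{itemize}
This proves the claim. For small $|\gamma|$, the bound \eqref{a3} is therefore
preserved by the usual iteration, in which $g$ is transported by the field of the
previous density. The solution thus satisfies \eqref{a3}, which gives statement 2
of the proposition, and
\begin{equation}\label{a4}
|\widehat{\rho^1}_n(t)|\le C\eps\,e^{-|n|(1+t)/4}.
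\end{equation}

\medskip
\noindent\emph{Step 2: regularity in time.} We prove that, on the whole line,
\begin{equation}\label{a5}
|\partial_t^i\partial_y^KE^1|\le C_K\,\eps|\gamma|\,e^{-c|t|}
\qquad\text{for }i\le r\text{ and all }K .
\end{equation}
For $i=0$ this follows from \eqref{a4}. Suppose it holds for $i\le j$, where
$j\le r-1$. Since $E^0$ has $r-1$ bounded time derivatives, $E$ satisfies the
same bounds without the factor $|\gamma|$. It suffices to show that, for $t\ge0$
and $n\ne0$,
\begin{equation}\label{a6}
\|\widehat{\rho^1}_n\|_{\mathcal C^{j+3/2}([t-1,t+1])}\le C\eps\,(|n|(1+t))^C .
\end{equation}
Indeed, interpolation with \eqref{a4} then gives \eqref{a5} for $i=j+1$. We
treat separately the two parts of the initial datum, both transported by $E$.

The first part is $F(w+\zeta)$, where
$$\zeta(t,y,w)=-\int_0^\infty E(t-s,X(s))\,ds,$$
$$X''=E(t-s,X),\qquad X(0)=y,\qquad X'(0)=-w .$$
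Differentiating in $t$ or $y$ at fixed $s$ produces no power of $w$. Since
$\partial_yE$ decays exponentially, the linearized flow grows only polynomially.
So $\partial_t^i\partial_y^K\zeta=O(\eps(1+t)^C)$ for $i\le j$, uniformly in $w$.
The same bounds hold for the deviations from constants of
$\rho^F=\int F(w+\zeta)\,dw$ and $\Pi^F=\int w^2F(w+\zeta)\,dw$. The identity
$$\partial_t^2\rho^F=\partial_y^2\Pi^F-\partial_y(E\rho^F)$$
gives two more time derivatives. This proves \eqref{a6} for the first part.

For the second part, let $X(t)=y+wt+\xi(t)$ be the forward trajectory. The
contribution to $\widehat{\rho^1}_n$ is
$$
\frac\beta{2\pi}\iint\Re(iae^{iy})\,e^{-in(y+wt)}\big(e^{-in\xi}-1\big)\,dy\,dw .
$$
Since $\ddot\xi=E(t,X)$, we have
$|\partial_t^i\xi|\le C\eps(1+t)^C\jb w^{(i-2)_+}$ for $i\le j+2$. If $j\le1$
this suffices, because $r\ge7$.

If $j\ge2$ and $|w|\ge1$, we integrate by parts twice in time, using
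$$E(t,X)=\dot X^{-1}\Big(\frac d{dt}-\partial_t\Big)(\partial_y^{-1}E)(t,X).$$
There are no boundary terms at $t=0$. We get $|\dot\xi|\le C\eps/|w|$ and
$|\xi|\le C\eps(1+t)/w^2$. So, for $i\le j+2$, the $i$-th time derivative of the
integrand is at most $C\eps(|n|(1+t))^C\jb w^{i-2-r}$. Its norm in
$\mathcal C^{j+3/2}$ then carries the weight $\jb w^{j-1/2-r}\le\jb w^{-3/2}$,
which is integrable. This proves \eqref{a6}.

\medskip
\noindent\emph{Step 3: the scattering map.} We have
$W-w=\int_0^\infty E(t,X(t))\,dt$. By Step 1,
\begin{equation}\label{a7}
W-w=\eps\,\Re(ae^{iy})+O(\eps|\gamma|),
\end{equation}
and all derivatives of $W-w$ are $O(\eps)$.

For $|w|\ge1$ and $t>0$, set $p=\sum_{i=1}^rw^{-i}p_i(t,y)$, where the $p_i$ have
zero mean and
$$
\partial_yp_1=E,\qquad
\partial_yp_{i+1}=-\partial_tp_i-\frac12\partial_y\sum_{i'+i''=i}p_{i'}p_{i''} .
$$
Then $p_i=(-1)^{i-1}\partial_t^{i-1}\partial_y^{-i}E+O(\eps^2)$, and the
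nonlinear terms involve at most $i-3$ time derivatives. At $t=0^+$ all the $p_i$
vanish except $p_r$, whose value comes from $E^0$ only. By \eqref{a5},
$$
\mathcal R:=\partial_tp+(w+p)\partial_yp-E
=(-1)^{r-1}w^{-r}\partial_t^r\partial_y^{-r}E^0
+O(\eps|\gamma|\,|w|^{-r}e^{-ct}).
$$
The function $z=\dot X-w-p(t,X)$ satisfies
\begin{equation}\label{a8}
\dot z=-z\,\partial_yp-\mathcal R,\qquad z(0^+)=-w^{-r}p_r(0^+,y),\qquad
z(\infty)=W-w .
\end{equation}
Since $E^0$ is smooth for $t>0$, one more integration by parts shows that the
first term of $\mathcal R$ contributes $O(\eps|w|^{-r-1})$. Likewise, repeated
integration by parts in $\int E^0(t,y+wt)\,dt$ gives
$\eps\,\Re(ae^{iy})=z(0^+)+O(\eps|w|^{-r-1})$. Therefore
\begin{equation}\label{a9}
|W-w-\eps\,\Re(ae^{iy})|\le C\eps\,\big(|\gamma|+|w|^{-1}\big)|w|^{-r}.
\end{equation}

We use \eqref{a9} for large $|w|$ and \eqref{a7} for bounded $|w|$. The left side
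of \eqref{a9} is then at most $\nu_1\eps\jb w^{-r}$, with $\nu_1\to0$ as
$\gamma\to0$. Finally we differentiate \eqref{a8} in $(y,w)$. The derivatives of
$X$ grow at most polynomially in $t$, while $p$ and $\mathcal R$ decay
exponentially. Hence all derivatives of $W-w$ are $O(\eps\jb w^{-r})$.
Interpolation on unit boxes gives \eqref{kick}. \qed

\end{document}
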